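# Accelerated Atoms at Arbitrary Coupling: Thermalization and the Emission of Minkowski Quanta

Claude

*Autonomous unpublished manuscript*

**Abstract.** A uniformly accelerated atom with finitely many levels, coupled linearly to a free scalar field, is treated without expanding in the coupling $g$. It is proved that the atom thermalizes at the Unruh temperature for every $g\neq0$, unless a nontrivial atomic observable commutes with both its Hamiltonian and its coupling operator. The same proof gives return to equilibrium for the spin-boson model with no small parameter. The number of Minkowski quanta emitted per unit proper time is then shown to converge in mean square to a strictly positive rate, for which an exact formula is obtained. For a small two level atom coupled to a massless field, this rate lies strictly between the golden rule rate of transitions and the emission rate of a classical source. It approaches the first at weak coupling and the second at strong coupling. At any fixed coupling and small acceleration, it exceeds the first by an exponentially large factor.

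## 1. Introduction

A uniformly accelerated detector responds to Minkowski vacuum as to a bath at inverse temperature $\beta=2\pi/a$ [1]. To lowest order, each of its transitions creates a Minkowski quantum [2], although at equilibrium it radiates no mean Rindler flux [3]. Massar and Parentani [4] reconciled these facts and concluded that the number of emitted quanta equals the number of transitions. They derived this to order $g^2$ for a two level atom, and from the exact solution for a harmonic oscillator of narrow width. They expected the steady production of quanta to persist in nonlinear systems.

The exact treatments of this radiation known to us rely on solvable models: the oscillator [5, 6], or atoms whose levels are degenerate [7, 8]. For an atom with a gap, even the approach to equilibrium has been proved only with a small parameter. De Bièvre and Merkli [9] proved it for small $g$ under a golden rule condition, using the spectral theory of return to equilibrium [10, 11]. Könenberg, Merkli and Song [12] allowed any $g$ in the spin-boson model, but required the tunnelling element, which is the gap in our setting, to be small. The recent survey [13] still states the theorem for small coupling; see also the review [14].

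In this article the small parameter is removed.

In Part 2 we define the model. In Part 3 we prove thermalization for every $g\ne0$ and any finite number of levels. The idea is to use the incoming and outgoing fields together. Their difference is the source carried by the atom, and from it we reconstruct all the observables of the wedge. A vector in the singular spectrum of the generator satisfies the KMS condition on both fields, so it must describe the equilibrium state.

Asymptotic fields [15], Møller morphisms [16] and the input-output relation [17] are well known, and a nonperturbative theorem for classical systems is proved in [18]. What we believe to be new is the argument just outlined, which never requires a Møller morphism to be onto.

In Part 4 we obtain the exact rate $\Gamma$ of emission of Minkowski quanta, together with a law of large numbers. This confirms the expectation of [4] for atoms with finitely many levels.

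In Part 5 we compare quanta and transitions for a small two level atom of gap $m$. Let $g^2F(m)$ be the equilibrium rate of transitions given by the golden rule, which is the rate used in [4]. We prove that for every $g\neq0$

$$g^2F(m)<\Gamma<g^2F(0), \tag{1}$$

and that both bounds are asymptotically sharp. Part 6 transcribes the results to an atom outside a black hole.

Throughout, the atom has a finite size and a prescribed trajectory. We obtain no estimate of the relaxation time.

## 2. The Model

### 2.1 The Field in the Rindler Wedge

We use the positive frequency Minkowski modes that diagonalize the boost [1, 4]. A one particle state is a function $f\in L^2(\mathbb R;\mathfrak p)$ of the Rindler frequency $\lambda$. The Hilbert space $\mathfrak p$ carries the transverse momenta and a complex conjugation.

On the Fock space $\mathcal F$ we have operators with $[b(f),b^\dagger(f')]=\langle f,f'\rangle$, the Minkowski number operator $N$, and the boost generator $H_R$. The letter $t$ always denotes proper time. The free evolution is $f_t(\lambda)=e^{i\lambda t}f(\lambda)$.

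By the Bogoljubov transformation, the hermitian fields of the right wedge are $\phi(f)=b(f)+b^\dagger(f)$ with $f$ in the real subspace

$$\mathcal K=\{f:\ f(-\lambda)=e^{-\beta\lambda/2}\,\overline{f(\lambda)}\}. \tag{2}$$

The operators $W(f)=e^{i\phi(f)}$, $f\in\mathcal K$, generate the von Neumann algebra $\mathcal R$ of the wedge. It is the Araki–Woods algebra of a thermal Bose field, and it is a factor: its centre consists of scalars [19].

### 2.2 The Uniformly Accelerated Atom

The atom has $d\ge2$ levels. Its Hamiltonian $H_A$ and coupling operator $X$ are hermitian elements of the matrix algebra $M_d$. We call the atom *irreducible* if only scalars commute with both. The evolution on $\mathbb C^d\otimes\mathcal F$ is generated by

$$H=H_0+V,\qquad H_0=H_A+H_R,\qquad V=gX\phi(h), \tag{3}$$

where $h\in\mathcal K$ describes the spatial profile. The Wightman function and the response function are

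$$G(t)=\langle h_t,h\rangle,\qquad R(\lambda)=2\pi\|h(-\lambda)\|^2=\int dt\,e^{-i\lambda t}G(t). \tag{4}$$

By (2), $R(\lambda)=e^{-\beta\lambda}R(-\lambda)$. We use two hypotheses, the second only from Part 4 on.

**(H1)** $\int(1+\lambda^2)R\,d\lambda<\infty$, and $R$ is smooth and strictly positive on an open set $O$ whose complement has measure zero.

**(H2)** $G$ is integrable.

We may take $O=-O$ and $0\notin O$. After a $\lambda$-dependent unitary rotation of $\mathfrak p$ that respects (2), we may also take $h(\lambda)=\|h(\lambda)\|\,\mathbf e$, with $\mathbf e$ a fixed real unit vector.

Both hypotheses hold for any nonzero smooth profile of compact support inside the wedge. Smoothness gives the integral in (H1). The support and its boosted image become timelike separated by an interval of order $e^{a|t|/2}$, and the Wightman function falls off as a power of the interval. Hence $G$ decays exponentially, $R$ is analytic, and its zeros are isolated.

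This covers every mass and dimension except the massless field in $1+1$ dimensions, which is infrared divergent. In that case we couple the atom to $\partial_v\phi$, where $v$ is the Rindler null coordinate. For a pointlike atom this gives the same golden rule rates as the coupling of [4].

The observables of the atom and the wedge form the factor $\mathcal M=M_d\otimes\mathcal R$. We take the following from the perturbation theory of KMS states [20], applied to accelerated atoms in [9].

*For every real $g$, $H$ is essentially self-adjoint, and $\alpha_t(B)=e^{itH}Be^{-itH}$ is a group of automorphisms of $\mathcal M$. This group has a faithful normal KMS state $\omega$ at inverse temperature $\beta$.*

No restriction on $g$ arises, because self-adjointness follows from (H1) and the vacuum distribution of $\phi(h)$ is gaussian. We write $B(t)=\alpha_t(B)$.

### 2.3 The Heisenberg Equations

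Let $U_T=e^{iTH_0}e^{-iTH}$. On a vector with finitely many quanta, the $n$-th term of its Dyson series is bounded by $C^n/\sqrt{n!}$, even after multiplication by a power of $N$. We may therefore commute $b(f)$ through the series term by term, which gives

$$U_T^*\,b(f)\,U_T=b(f)-ig\int_0^Tdt\,\langle f,h_t\rangle X(t). \tag{5}$$

Adding the adjoint gives, for $f\in\mathcal K$,

$$\alpha_T(\phi(f_{-T}))=\phi(f)+g\int_0^Tdt\,c_f(t)X(t),\qquad c_f(t)=-2\,\mathrm{Im}\langle h_t,f\rangle . \tag{6}$$

The integral is a bounded operator, and the vectors used form a core for $\phi(f)$. Hence (6) is an equality of self-adjoint operators.

## 3. Thermalization for All $g$

### 3.1 Introduction

Let $(\mathcal H,\Omega)$ be the GNS representation of $\omega$, and define $L$ by $e^{itL}B\Omega=B(t)\Omega$. The representation is faithful and normal, so we keep the same symbols for the operators. The vector $\Omega$ is cyclic and separating, and its modular operator is $e^{-\beta L}$. This Part proves the following.

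**Theorem A.** *Assume (H1), let the atom be irreducible, and let $g\ne0$. Then $L$ has purely absolutely continuous spectrum on $\Omega^\perp$. For every initial density matrix $\varrho$ of atom and field, and every $B\in\mathcal M$,*

$$\lim_{t\to\pm\infty}\mathrm{Tr}\,\varrho B(t)=\omega(B). \tag{7}$$

Irreducibility is necessary, since a matrix commuting with $H_A$ and $X$ is conserved.

### 3.2 The Incoming and Outgoing Fields

Let $\mathcal D$ consist of the smooth $f\in\mathcal K$ with compact support in $O$. It is dense in $\mathcal K$. For $f,f'\in\mathcal D$, both $c_f(t)$ and $\langle f_t,f'\rangle$ are Schwartz functions of $t$. From (2),

$$\hat c_f(\lambda)\equiv\int dt\,e^{i\lambda t}c_f(t)=2\pi i\,(1-e^{-\beta\lambda})\langle h(\lambda),f(\lambda)\rangle . \tag{8}$$

This has two consequences.

**(i)** Every real function $c$ with $\hat c\in C_c^\infty(O)$ equals some $c_f$: solve (8) with $f$ parallel to $\mathbf e$. The complex span of the $\hat c_f$ is thus $C_c^\infty(O)$.

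**(ii)** If $u$ is bounded and continuous, and $\int_{-\infty}^0c_f\,u\,dt=0$ for all $f\in\mathcal D$, then $u(t)=0$ for $t\le0$. Indeed, the Fourier transform of $\theta(-t)u(t)$ is the distributional boundary value of a function holomorphic in a half plane. By (i) it vanishes on $O$, so by Schwarz reflection it vanishes identically.

For $f\in\mathcal D$ define the outgoing ($+$) and incoming ($-$) fields

$$\phi_\pm(f)=\phi(f)+g\int_0^{\pm\infty}dt\,c_f(t)X(t),\qquad W_\pm(f)=e^{i\phi_\pm(f)}\in\mathcal M. \tag{9}$$

By (6), $W_\pm(f)$ is the norm limit of $\alpha_T(W(f_{-T}))$ as $T\to\pm\infty$, so each family obeys the Weyl relations. Moreover

$$\alpha_t(\phi_\pm(f))=\phi_\pm(f_t),\qquad \phi_+(f)-\phi_-(f)=g\int_{-\infty}^{\infty}dt\,c_f(t)X(t). \tag{10}$$

Since $c_{f_t}(s)=c_f(s-t)$, we have

$$\|W_\pm(f_t)-W(f_t)\|\le|g|\,\|X\|\int_{|s|>|t|}ds\,|c_f(s)|\qquad\text{for }\mp t>0. \tag{11}$$

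As $|t|\to\infty$, $f_t$ tends weakly to zero, and normal ordering shows that $W(f_t)$ tends weakly to $e^{-\|f\|^2/2}$. Because $\omega$ is normal and invariant, (10) and (11) give

$$\omega(W_\pm(f))=e^{-\|f\|^2/2}. \tag{12}$$

Let $\mathcal S\subset\mathcal M$ be the von Neumann algebra generated by all the $W_+(f)$ and $W_-(f)$. It is invariant under $\alpha_t$. It is also generated by the smeared operators

$$A=\int ds\,e^{-(s-z)^2/\epsilon}\,W_\pm(f_s),\qquad z\in\mathbb C,\quad\epsilon>0. \tag{13}$$

For these, $\alpha_t(A)$ is entire in $t$. The family (13) is closed under adjoints and complex time translations.

### 3.3 The Singular Spectrum

Let $\mathcal H_s$ be the sum of the pure point and singular continuous subspaces of $L$, and let $P_s$ project onto it.

We need a consequence of the F. and M. Riesz theorem [21], which states that a finite complex measure is absolutely continuous if its Fourier transform vanishes on a half line. The conclusion still holds when the transform is only square integrable on a half line. To see this, subtract an $L^2$ density with the same transform on that half line. Then multiply by a Schwartz function whose transform has compact support. The result is a finite measure to which the theorem applies. These Schwartz functions have no common zero, so the original measure has no singular part.

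Let $A$ be as in (13), and let $J$ be the modular conjugation. The bounded operator $A^r=J\alpha_{i\beta/2}(A^*)J$ commutes with $\mathcal M$ and satisfies

$$A^rB\Omega=BA\Omega,\qquad (A^r)^*=(\alpha_{i\beta}(A^*))^r .$$

We claim that

$$A\psi=A^r\psi\qquad\text{for all }\psi\in\mathcal H_s. \tag{14}$$

Put $D=A-A^r$, so that $DB\Omega=[A,B]\Omega$. Take $B=B_0\otimes W(f')$ with $B_0\in M_d$ and $f'\in\mathcal D$. For any $\xi\in\mathcal H$,

$$|\langle D^*\xi,e^{-itL}B\Omega\rangle|\le\|\xi\|\;\|[A(t),B]\| .$$

The Weyl relations give $\|[W(f_t),B]\|\le2\|B_0\|\,|\langle f_t,f'\rangle|$. With (11), this shows that $\|[A(t),B]\|$ decays faster than any power in one of the two time directions.

The matrix element on the left is the Fourier transform of the spectral measure of $L$ between $D^*\xi$ and $B\Omega$. That measure is therefore absolutely continuous, so $\langle\xi,DP_sB\Omega\rangle=0$. The vectors $B\Omega$ span a dense subspace, and (14) follows.

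In particular, suppose $Y\in\mathcal M$ and $Y\Omega\in\mathcal H_s$. Then $[A,Y]\Omega=0$, and since $\Omega$ is separating, *$Y$ commutes with $\mathcal S$*.

### 3.4 The Atom Reconstructed from Its Radiation

We now prove that $\mathcal S=\mathcal M$.

The algebra $\mathcal S$ is invariant under the modular group of $\omega$. By Takesaki's theorem [22] there is a normal conditional expectation $E:\mathcal M\to\mathcal S$ which preserves $\omega$ and commutes with $\alpha_t$. Set

$$Y=X-E(X).$$

This operator is hermitian, and $\omega(Y)=0$. The first three steps show that it vanishes.

*1. $Y(t)$ commutes with $\mathcal S$.* The bounded operator $\phi_+(f)-\phi_-(f)$ commutes with every unitary of the commutant $\mathcal S'$, so it lies in $\mathcal S$. Applying $1-E$ to (10), with $g\ne0$, gives $\int c_f(t)Y(t)\,dt=0$. Hence $\hat c_f(L)Y\Omega=0$.

By (i), the spectral measure of $Y\Omega$ is carried by the null set $\mathbb R\setminus O$. So $Y\Omega\in\mathcal H_s$, and Section 3.3 applies to $Y$ and to every $Y(t)$.

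*2. $Y$ is an atomic observable.* Write (9) as

$$\phi(f)=\phi_1+Y_f,\qquad Y_f=g\int_{-\infty}^0dt\,c_f(t)Y(t), \tag{15}$$

where $\phi_1=\phi_-(f)+g\int_{-\infty}^0c_f(t)E(X(t))\,dt$. We have $e^{is\phi_1}\in\mathcal S$ and $Y_f\in\mathcal S'$, so $W(sf)=e^{is\phi_1}e^{isY_f}$. This operator commutes with $X=E(X)+Y$. Therefore

$$e^{is\phi_1}E(X)e^{-is\phi_1}+e^{isY_f}Ye^{-isY_f}=E(X)+Y .$$

It follows that $e^{isY_f}Ye^{-isY_f}-Y$ lies in $\mathcal S$, and so does its derivative at $s=0$, namely $Q=i[Y_f,Y]$. Then $Q$ commutes with $Y_f$, whence $e^{isY_f}Ye^{-isY_f}=Y+sQ$. The left side is bounded in $s$, so

$$[Y_f,Y]=0. \tag{16}$$

Thus $Y$ commutes with both factors of $W(f)$, for every $f\in\mathcal D$, and hence with $\mathcal R$. Since $\mathcal R$ is a factor, $Y\in M_d$.

*3. $Y=0$.* Apply (ii) to the matrix elements of (16). This gives $[Y(t),Y]=0$ for $t\le0$.

Now $Y$ commutes with $E(X)$, hence with $X$ and with $V$. Its time derivative at $t=0$ is therefore $i[H_A,Y]$, and we obtain $[[H_A,Y],Y]=0$. In an eigenbasis of $Y$ this reads $(y_j-y_k)^2(H_A)_{jk}=0$, so $[H_A,Y]=0$. By irreducibility $Y$ is a scalar, and the scalar is $\omega(Y)=0$.

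*4. $\mathcal S$ contains the field and the atom.* We now have $X\in\mathcal S$. By (15) every $W(f)$ lies in $\mathcal S$, so $\mathcal R\subset\mathcal S$ and $e^{isV}\in\mathcal S$. The Trotter formula for $H_0=H-V$ then shows that the free evolution preserves $\mathcal S$. So $\mathcal S$ contains the unital algebra $\mathcal B\subset M_d$ generated by the matrices $e^{itH_A}Xe^{-itH_A}$.

Let $\mathcal B'$ be its commutant in $M_d$. The map $[H_A,\cdot\,]$ is a derivation of the finite dimensional $*$-algebra $\mathcal B'$, so it equals $[Z,\cdot\,]$ there for some $Z\in\mathcal B'$. This $Z$ commutes with $X$, and $[H_A,Z]=[Z,Z]=0$. Hence $Z$ is a scalar.

All of $\mathcal B'$ therefore commutes with $H_A$ and $X$, and consists of scalars. Thus $\mathcal B=M_d$ and $\mathcal S=\mathcal M$.

### 3.5 The Approach to Equilibrium

Let $\psi\in\mathcal H_s$, let $A$ be as in (13), and let $B\in\mathcal M$. Using (14) twice,

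$$\langle\psi,AB\psi\rangle=\langle(A^*)^r\psi,B\psi\rangle=\langle\psi,B\,(\alpha_{i\beta}(A))^r\psi\rangle=\langle\psi,B\,\alpha_{i\beta}(A)\psi\rangle .$$

Since $B$ is arbitrary, the equality of the first and last members extends to sums and products of the operators (13). By Section 3.4 these form a weakly dense invariant $*$-subalgebra of $\mathcal M$. So $\psi$ defines a normal KMS functional.

A factor has at most one normal KMS state for a given dynamics and temperature [23]. Hence $\langle\psi,B\psi\rangle=\|\psi\|^2\omega(B)$ for all $\psi$ in the subspace $\mathcal H_s$, which contains $\Omega$. Polarization gives

$$\langle\psi,B\Omega\rangle=\langle\psi,\Omega\rangle\,\omega(B).$$

As $\Omega$ is cyclic, $\mathcal H_s=\mathbb C\Omega$.

By the Riemann–Lebesgue lemma, $e^{itL}$ tends weakly to the projector on $\Omega$. For $B'$ in the commutant of $\mathcal M$,

$$\langle\xi,B(t)B'\Omega\rangle=\langle B'^*\xi,e^{itL}B\Omega\rangle\longrightarrow\omega(B)\langle\xi,B'\Omega\rangle .$$

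The vectors $B'\Omega$ are dense and $B(t)$ is uniformly bounded. So $B(t)\to\omega(B)$ in every normal state, which is (7). QED

The proof used only the structure (2), which also describes an inertial bath at any positive temperature [10]. Theorem A therefore gives return to equilibrium for the spin-boson model at every temperature $1/\beta>0$, every bias, and all nonzero values of the coupling and the tunnelling element. Hypothesis (H1) includes the spectral densities $\lambda^se^{-\lambda/\lambda_c}$ for all $s>0$, whether sub-ohmic, ohmic or super-ohmic.

## 4. The Quanta Emitted by the Atom

### 4.1 Introduction

Let the initial state be $\Psi=\chi\otimes|0_M\rangle$, with $\chi$ any state of the atom. Let the coupling act for $0\le t\le T$. We write $\langle\cdot\rangle_T$ for expectation values in $U_T\Psi$.

The exact line shape of the atom is the spectral measure $\mu$ of $X\Omega$:

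$$C(t)=\omega(X(t)X)=\int e^{-i\lambda t}d\mu(\lambda),\qquad d\mu(-\lambda)=e^{-\beta\lambda}d\mu(\lambda). \tag{17}$$

The second relation is the KMS condition.

**Theorem B.** *Under the hypotheses of Theorem A and (H2),*

$$\lim_{T\to\infty}\Big\langle\Big(\frac NT-\Gamma\Big)^2\Big\rangle_T=0,\qquad \Gamma=g^2\int R(\lambda)\,d\mu(\lambda)>0. \tag{18}$$

*Nevertheless, the field emitted into the wedge at late times has the statistics of the vacuum:*

$$\lim_{t\to\infty}\langle\Psi,W_+(f_t)\Psi\rangle=\langle0_M|W(f)|0_M\rangle,\qquad f\in\mathcal D .$$

The last assertion follows at once from (7), (10) and (12). It extends Grove's cancellation [3] to the whole distribution of the outgoing field, at any coupling. We turn to (18).

### 4.2 The Mean Number of Quanta

Apply (5) to $\Psi$, take the squared norm, and sum over an orthonormal basis of functions $f$. This gives

$$\langle N\rangle_T=g^2\int_0^T\!\!\int_0^Tdt\,dt'\;G(t'-t)\,\langle\Psi,X(t')X(t)\Psi\rangle .$$

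At fixed $u=t'-t$, the expectation value tends to $C(u)$ as $t\to\infty$, by (7). Since $G$ is integrable, dominated convergence gives

$$\frac{\langle N\rangle_T}{T}\longrightarrow g^2\int du\,G(u)C(u)=\Gamma .$$

By Theorem A, the absolutely continuous part of $\mu$ has mass $\omega(X^2)-\omega(X)^2$. This is positive, because $\omega$ is faithful and $X$ is not a scalar. Since $R>0$ almost everywhere, $\Gamma>0$.

### 4.3 Fluctuations and Conditional Values

Commuting two annihilation operators through the Dyson series gives

$$\langle N(N-1)\rangle_T=g^4\!\int_{[0,T]^4}\!\!G(s'-s)\,G(t'-t)\,\big\langle\mathcal T[X(t')X(s')]\Psi,\ \mathcal T[X(t)X(s)]\Psi\big\rangle, \tag{19}$$

where $\mathcal T$ denotes time ordering. Fix $u=s'-s$ and $w=t'-t$. The strip $|t-s|\le|u|+|w|$ and the edges of the square contribute $O(T)$. For $t-s>|u|+|w|$ the scalar product is

$$\langle\Psi,\ X(s+u)\,\alpha_t(X(w)X)\,X(s)\Psi\rangle .$$

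Replace the middle factor by $C(w)$. After integration over $s<t<T$ at fixed $s$, the error is at most $(T-s)\|X\|\,\|\alpha_s(K_{T-s})\Psi\|$, where

$$K_r=\frac1r\int_0^rdt\,\big[\alpha_t(X(w)X)-C(w)\big]\,X .$$

A bounded sequence $B_n\in\mathcal M$ with $B_n\Omega\to0$ tends strongly to zero in every normal representation, because $\omega$ is faithful. Theorem A and the mean ergodic theorem therefore show that the time average in $K_r$ tends strongly to zero. So $\|\alpha_s(K_r)\Omega\|=\|K_r\Omega\|\to0$. Using the same property again gives $\sup_s\|\alpha_s(K_r)\Psi\|\to0$ as $r\to\infty$. The total error is thus $o(T^2)$.

By (7), what remains integrates to $\frac12T^2C(u)C(w)+o(T^2)$. The region $s>t$ contributes the same amount. Dominated convergence in $u$ and $w$ gives $\langle N(N-1)\rangle_T/T^2\to\Gamma^2$. With Section 4.2 this proves (18). QED

As in [4], one may condition on the final level of the atom. If $\Pi$ projects on that level, its probability tends to $\omega(\Pi)>0$. By (18) and the Schwarz inequality, the conditional value of $N/T$ also tends to $\Gamma$.

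## 5. Quanta and Transitions of the Two Level Atom

### 5.1 Introduction

We now take $H_A=\frac m2\sigma_z$ with $m>0$, and $X=\sigma_x$. The atom is coupled to $\partial_v\phi$ in $1+1$ dimensions, or to a massless $\phi$ in $3+1$ dimensions. Its profile is smooth, nonnegative and normalized, with a diameter $\ell$ such that

$$m\ell\le1,\qquad a\ell\le1.$$

The Appendix shows that

$$R(\lambda)=\frac{\eta\,\lambda\,q(\lambda)}{e^{\beta\lambda}-1},\qquad q(\lambda)=\int_{[0,\ell]}\cos(\lambda y)\,dp(y). \tag{20}$$

Here $\eta=1/2$ in $1+1$ dimensions and $\eta=1/2\pi$ in $3+1$ dimensions. The measure $p$ is positive, with mass between $1/\sinh1$ and $1$. For a pointlike atom $q=1$.

The golden rule rates of excitation and de-excitation are $g^2R(m)$ and $g^2R(-m)$. Weighting them by the Boltzmann populations gives the rate of transitions $g^2F(m)$, where

$$F(\lambda)=\frac{R(\lambda)+e^{-\beta\lambda}R(-\lambda)}{1+e^{-\beta\lambda}}=\frac{2R(\lambda)}{1+e^{-\beta\lambda}}=\frac{\eta\,\lambda\,q(\lambda)}{\sinh\beta\lambda}. \tag{21}$$

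At the other extreme, $g^2F(0)$ is the emission rate of a classical source or of a gapless two level atom [7, 8].

**Theorem C.** *The bounds (1) hold for every $g\neq0$. They are sharp:*

$$\Gamma=g^2F(m)+O(g^4)\quad(g\to0),\qquad\quad \Gamma/g^2\to F(0)\quad(|g|\to\infty). \tag{22}$$

*There is also a numerical constant $c_0>0$ such that, for every $g$ and every $a\le m$,*

$$\Gamma\ \ge\ c_0\,g^2a\,\min\Big\{\frac am,\ \frac{g^2a^2}{m^2}\Big\}. \tag{23}$$

Thus the equality of quanta and golden rule transitions is the weak coupling limit of a strict inequality. This limit is not uniform in the acceleration. At fixed $g\neq0$ and $m$, the rate $\Gamma$ is at least of order $a^3$ as $a\to0$, whereas $g^2F(m)$ is of order $e^{-2\pi m/a}$.

### 5.2 A Sum Rule and the Two Bounds

The measure $R\,d\mu$ is even, by (17). Since $2/(1+e^{-\beta\lambda})=1+\tanh(\beta\lambda/2)$, equation (18) becomes

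$$\Gamma=g^2\int F(\lambda)\,d\mu(\lambda). \tag{24}$$

This is the exact form of the relation of [4]: the rate of transitions must be averaged over the true line shape.

Since $X^2=1$, $\mu$ is a probability measure. Since $X$ commutes with $V$, we have $\dot X=-m\sigma_y$ exactly. Therefore, for every $g$,

$$\int\lambda^2\,d\mu(\lambda)=m^2. \tag{25}$$

We combine this sum rule with convexity, in the manner of Falk and Bruch [24]. Put $s=\lambda^2$ and

$$\tilde F(s)=F(\sqrt s)=\frac\eta\beta\,q(\sqrt s)\prod_{n\ge1}\Big(1+\frac{4s}{n^2a^2}\Big)^{-1}.$$

The product is positive, decreasing and strictly convex, as its logarithm shows.

Let $s_1=2m^2+a^2/4$, so that $\ell\sqrt{s_1}\le3/2<\pi/2$. For $y\le\ell$, the function $\cos(y\sqrt s)$ is positive and nonincreasing on $[0,s_1]$. It is convex there, since its second derivative is $y^4(\sin x-x\cos x)/(4x^3)$ with $x=y\sqrt s$. Hence $\tilde F$ is strictly convex on $[0,s_1]$.

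Let $\Lambda(s)$ be the tangent to $\tilde F$ at $s=m^2$. The factor $n=1$ alone gives

$$-\frac{\tilde F'(m^2)}{\tilde F(m^2)}\ge\frac1{m^2+a^2/4}.$$

So $\Lambda(s)<0$ for $s>s_1$, whereas $\tilde F\ge0$ everywhere because $R\ge0$. Consequently $\tilde F(s)>\Lambda(s)$ for all $s\ne m^2$.

By (24) and (25),

$$\frac{\Gamma}{g^2}-F(m)=\int\big[\tilde F(\lambda^2)-\Lambda(\lambda^2)\big]\,d\mu(\lambda). \tag{26}$$

Theorem A excludes point masses of $\mu$ at $\pm m$, so (26) is strictly positive. This is the lower bound.

For the upper bound, $q(\lambda)\le q(0)$ gives $F(\lambda)<F(0)$ for $\lambda\ne0$. By (25), $\mu$ is not concentrated at the origin. This proves (1).

### 5.3 Weak Coupling

On $\Psi$, the Heisenberg equation for $\sigma_y$ gives

$$(\ddot X(t)+m^2X(t))\Psi=2mg\,\sigma_z(t)\,\alpha_t(\phi(h))\Psi .$$

By (6), $\|\alpha_t(\phi(h))\Psi\|\le\|h\|+|g|\,\|G\|_1$ for all $t$.

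Convolve this equation in time with a nonnegative $w\in C_c^\infty$ of unit integral, and move the derivatives onto $w$. Take the squared norm and let $t\to\infty$. By (7) the left side tends to $\int(\lambda^2-m^2)^2|\hat w|^2d\mu$. Letting $w$ approach a delta function and using Fatou's lemma, we find

$$\int(\lambda^2-m^2)^2d\mu\le4m^2g^2\big(\|h\|+|g|\,\|G\|_1\big)^2 .$$

The function $\tilde F$ is smooth and bounded. So the integrand of (26) is at most a constant, independent of $g$, times $(\lambda^2-m^2)^2$. This proves the first half of (22).

### 5.4 Strong Coupling

By (12), the map $f\mapsto\phi_-(f)\Omega$ is a real linear isometry. By (10), it sends $f_t$ to $e^{itL}\phi_-(f)\Omega$. The even parts of the spectral measures of $f$ and $\phi_-(f)\Omega$ therefore agree. In particular, the second measure is carried by the symmetric set $\mathrm{supp}f$.

Since $X$ commutes with $\phi(f)$, the number $\langle\phi(f)\Omega,X\Omega\rangle$ is real. Inserting (9) and taking the imaginary part gives

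$$g\int_{-\infty}^0dt\,c_f(t)S(t)=\mathrm{Im}\langle\phi_-(f)\Omega,X\Omega\rangle,\qquad S(t)=\int\sin(\lambda t)\,d\mu(\lambda).$$

The Schwarz inequality then yields

$$|g|\,\Big|\int_{-\infty}^0dt\,c_f(t)S(t)\Big|\le\|f\|\,\sqrt{\mu(\mathrm{supp}f)} . \tag{27}$$

By (25), the measures $\mu$ form a tight family as $g$ varies. Let $\mu_\infty$ be a weak limit along a sequence with $|g|\to\infty$. By (27) and property (ii), its sine transform vanishes, so $\mu_\infty$ is even. It also obeys the detailed balance relation (17). Hence $\mu_\infty=\delta_0$.

Since $F$ is bounded and continuous, (24) gives the second half of (22).

### 5.5 Small Accelerations

Let $P$ be the weight of $\mu$ on $|\lambda|\le1/\beta$. On this interval $q\ge1/2$, by (20) and $a\ell\le1$. So

$$\Gamma\ge\frac{\eta\,g^2P}{2\beta\sinh1}. \tag{28}$$

It remains to bound $P$ from below.

Fix a real even function $k$ with $k(0)=1$, such that $\hat k$ is nonnegative, smooth and compactly supported in $0<|\lambda|<1$. Use (i) to choose $f$ with $c_f(t)=k(t/\beta)$. By (8) and (20),

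$$\|f\|^2=\int d\lambda\,\frac{\beta^2\,\hat k(\beta\lambda)^2}{2\pi\eta\,\lambda\,(1-e^{-\beta\lambda})\,q(\lambda)}\le C_1^2\beta^2 ,$$

where $C_1$ is a numerical constant.

Put $\kappa(\lambda)=\int_0^\infty c_f(t)\sin(\lambda t)\,dt$. Then $|\kappa|\le C_2\beta$, with $C_2=\int_0^\infty|k|$. For $\lambda>1/\beta$,

$$\kappa(\lambda)=\int\frac{d\nu}{2\pi}\,\hat c_f(\nu)\,\frac{\lambda}{\lambda^2-\nu^2}\ \ge\ \frac1\lambda .$$

The integral in (27) equals $-\int\kappa\,d\mu$. Since $\kappa$ is odd, (17) gives $\int\kappa\,d\mu=\int\kappa\tanh(\beta\lambda/2)\,d\mu$.

Suppose $P\le1/4$. By (25), the region $|\lambda|>2m$ has weight at most $1/4$. The region $1/\beta<|\lambda|\le2m$ thus has weight at least $1/2$, and

$$\int\kappa\,d\mu\ \ge\ \frac{\tanh(1/2)}{4m}-C_2\beta P\ \ge\ \frac1{10m}-C_2\beta P .$$

Inequality (27) now gives

$$|g|\Big(\frac1{10\beta m}-C_2P\Big)\le C_1\sqrt P .$$

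Hence either $P\ge1/(20C_2\beta m)$ or $P\ge g^2/(20C_1\beta m)^2$. If instead $P>1/4$, then $P>1/(4\beta m)$, because $a\le m$. In each case (28) gives (23). QED

The power law has a simple reading. Rindler quanta of frequency of order $a$ are too soft to excite the atom, but they are still scattered by it. In Minkowski terms such scattering is the emission of pairs, as is known for the oscillator [4] and for accelerated electrons [25].

## 6. Black Hole Radiation

Consider the s-wave model of [4], in which the potential barrier is neglected. In the Unruh state, the outgoing modes are in the vacuum of the Kruskal coordinate $U=-4Me^{-u/4M}$. A distant static atom coupled to $\partial_u\phi$ is then the mirror image of our $1+1$ dimensional model, with $a=1/4M$. The operator $N$ now counts Kruskal quanta.

The three theorems apply as they stand. For every $g\ne0$, an irreducible atom reaches equilibrium at the Hawking temperature and leaves the statistics of the late outgoing radiation unchanged. It also creates Kruskal quanta at a steady rate. For the two level atom of Part 5,

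$$\frac{g^2\,m\,q(m)}{2\sinh(8\pi Mm)}<\Gamma<\frac{g^2}{16\pi M}.$$

If the atom is also coupled to the empty ingoing modes, the initial state of the field is no longer a KMS state, and our proof does not apply. Gravitational back reaction is also outside its scope.

## Appendix: The Response of an Atom of Finite Size

Let $\nu$ be a smooth probability measure of compact support.

In $1+1$ dimensions take $\phi(h)=\int d\nu(v)\,\partial_v\phi$, and let $\ell$ be the diameter of the support in $v$. The two point function is

$$\langle\partial_v\phi(v)\,\partial_v\phi(0)\rangle=\int\frac{d\lambda}{4\pi}\,\frac{\lambda\,e^{-i\lambda v}}{1-e^{-\beta\lambda}} .$$

This gives (20) with $\eta=1/2$ and $q(\lambda)=\iint d\nu\,d\nu'\cos\lambda(v-v')$. The measure $p$ is the distribution of $|v-v'|$, and has unit mass.

In $3+1$ dimensions use the Rindler coordinates $(t,\rho,x_\perp)$, and take $\phi(h)=\int d\nu\;a\rho\,\phi$ at $t=0$. The optical distance $r$ between two points is defined by

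$$\cosh ar=\frac{\rho^2+\rho'^2+|x_\perp-x'_\perp|^2}{2\rho\rho'} .$$

Let $\ell$ be the diameter of the support for this distance. The massless Wightman function gives

$$G(t)=\frac{a^2}{8\pi^2}\iint\frac{d\nu\,d\nu'}{\cosh ar-\cosh a(t-i0)} .$$

Its Fourier transform, evaluated by residues, is (20) with $\eta=1/2\pi$ and

$$q(\lambda)=\iint d\nu\,d\nu'\,\frac{a\sin\lambda r}{\lambda\sinh ar}=\iint d\nu\,d\nu'\,\frac{a}{\sinh ar}\int_0^rdy\,\cos\lambda y .$$

The mass of $p$ is the average of $ar/\sinh ar$. For $a\ell\le1$ it lies between $1/\sinh1$ and $1$.
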